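\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Sob}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Quantitative isoperimetry for heat kernels]{A strong form of the quantitative isoperimetric inequality for heat kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp quantitative rearrangement inequality for the Dirichlet heat kernels of the Laplacian, of its fractional powers and of more general L\'evy generators. The gap controls the squares of the Fraenkel asymmetry and of the distance of the torsion function from that of a ball. In particular, the fractional Faber--Krahn inequality is stable with the optimal exponent $2$.
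\end{abstract}
\maketitle

\section{Introduction and statement of the results}

Among sets of given volume the ball has the least perimeter, the lowest fundamental frequency and the largest torsional rigidity, and it retains the most heat. For each of these statements one may ask how far from a ball an almost optimal set can be. Let $n\geq2$, let $B=B_1(0)\subset\R^n$ and let $|\Om|=|B|$. The usual way to measure this distance is the {\it Fraenkel asymmetry}
$$
\alpha(\Om):=\min_{z\in\R^n}|\Om\Delta B_1(z)|\,.
$$
For the perimeter the answer is
\begin{equation}\label{iso}
\alpha(\Om)^2\leq C\,[P(\Om)-P(B)]\,.
\end{equation}
This was proved by Fuglede \cite{F} for nearly spherical sets and by Fusco, Maggi and Pratelli \cite{FuMP} in general; see \cite{FMP,CL} for other proofs. Fusco and Julin \cite{FJ} showed that the oscillation of the normal may be added to $\alpha(\Om)$ in \eqref{iso}. Following \cite{CL}, they replace $\Om$ by the solution of a penalized problem, use regularity theory to see that this solution is nearly spherical, and conclude by a second order expansion.

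The same scheme, based this time on the regularity of free boundaries, led Brasco, De Philippis and Velichkov \cite{BDV} to the sharp quantitative Faber--Krahn inequality for the Laplacian,
\begin{equation}\label{fk}
\alpha(\Om)^2\leq C\,[\lambda_1(\Om)-\lambda_1(B)]\,,
\end{equation}
and to its analogues for the torsional rigidity and the Poincar\'e--Sobolev constants. Later the right hand side of \eqref{fk} was shown to control the first eigenfunction \cite{AKN} and the higher eigenvalues \cite{BLNP}. Recently Guerra, Machado and Ramos \cite{GMR} used the inequality of \cite{FJ} to obtain \eqref{fk} with a computable constant.

Much less is known for nonlocal operators and for quantities depending on time. For the fractional Laplacian $(-\Delta)^s$, the best result we know of is due to Brasco, Cinti and Vita \cite{BCV}, who proved \eqref{fk} with the exponent $3/s$ in place of $2$, leaving open the question of the optimal one. For the maximal expected lifetime of Brownian motion \cite{K} and for Talenti's comparison principle \cite{T,ABMP}, the estimates we know for general sets also have exponents larger than $2$. We are not aware of a sharp estimate for the heat content or for Luttinger's inequality \cite{L} on the heat trace, even in the case of the Laplacian.

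All these spectral and potential theoretic inequalities descend from the rearrangement inequality of Brascamp, Lieb and Luttinger \cite{BLL} for heat kernels. In this paper we prove the sharp stability of that inequality, and so of all of them at once.

We first introduce the operators. Let
$$
\phi(\xi)=b\,\xi+\int_0^\infty(1-e^{-\xi\theta})\,\Pi(d\theta),\qquad b\geq0,\quad \Pi\geq0,
$$
be a {\it Bernstein function}, and assume that for some $s\in(0,1]$ and $M\geq1$
\begin{equation}\label{phi}
\phi(1)\leq M\qquad\text{and}\qquad \phi(\xi)\geq \xi^s/M\quad\text{for }\xi\geq1\,.
\end{equation}
Examples of operators $\phi(-\Delta)$ are $-\Delta$, $(-\Delta)^s$, $-\Delta+(-\Delta)^s$ and $\sqrt{-\Delta+1}-1$. For an open set $\Om$, let $V(\Om)$ be the closure of $C_c^\infty(\Om)$ in the domain of the form
$$
\En(v):=\int_{\R^n}\phi(|\xi|^2)|\hat v(\xi)|^2\,d\xi\,.
$$
We denote by $P_t^\Om$ the associated Dirichlet heat semigroup, by $p_t^\Om$ its kernel, by $\lambda_j(\Om)$ the eigenvalues, by $G^\Om:=\int_0^\infty P_t^\Om\,dt$ the Green operator and by $u_\Om:=G^\Om1$ the torsion function. All functions are extended by zero outside $\Om$. The asymmetry index that we are going to control is
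$$
A(\Om):=\inf_{z\in\R^n}\Bigl\{|\Om\Delta B_1(z)|+\|u_\Om-u_{B_1(z)}\|_{L^1(\R^n)}\Bigr\}\,.
$$
Its second term detects defects, such as slits, which have zero volume and are invisible to $\alpha(\Om)$. Writing $f^*$ for the symmetric decreasing rearrangement of $f$, we can now state the main result.

\begin{theorem}\label{main}
Let $n\geq2$, let $\phi$ satisfy \eqref{phi} and let $t>0$. There exists $c=c(n,s,M,t)>0$, locally uniform in $t$, such that for every open set $\Om\subset\R^n$ with $|\Om|=|B|$ and all nonnegative $f,g\in L^1(\Om)$
\begin{equation}\label{main1}
\langle f,P_t^\Om g\rangle\leq\langle f^*,P_t^Bg^*\rangle-c\,A(\Om)^2\,\|f\|_{L^1}\|g\|_{L^1}\,.
\end{equation}
Moreover,
\begin{equation}\label{main2}
\Tr P_t^\Om\leq\Tr P_t^B-c\,A(\Om)^2\,.
\end{equation}
\end{theorem}

Notice that no regularity, boundedness or connectedness is required of $\Om$, and that $c$ does not depend on $f$ and $g$. The choice $f=g=1$ gives the stability of the heat content, while letting $f$ and $g$ concentrate at two points we get
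$$
\sup_{x,y}p_t^\Om(x,y)\leq p_t^B(0,0)-c\,A(\Om)^2\,.
$$
The same constant works for all the operators $(-\Delta)^{s'}$ with $s\leq s'\leq1$. Other volumes are covered by rescaling $\phi$.

To state the consequences for elliptic problems, set
$$
\Sob_q(\Om):=\inf\{\En(v):\,v\in V(\Om),\ \|v\|_{L^q}=1\}\,.
$$
Thus $\Sob_2=\lambda_1$, and $1/\Sob_1(\Om)$ is the torsional rigidity $T(\Om):=\int u_\Om\,dx$.

\begin{corollary}\label{cor}
Let $\phi$ and $\Om$ be as in Theorem~\ref{main}. The following hold with positive constants depending only on $n,s,M$ and on the subscript.
\begin{itemize}
\item[(i)] If $1\leq q<2n/(n-2s)$, then $\Sob_q(\Om)-\Sob_q(B)\geq c_q\,A(\Om)^2$.
\item[(ii)] If $0\leq f\in L^1(\Om)$, $E\subset\Om$ is measurable and $E^*$ is the centered ball with the same volume, then
$$
\int_EG^\Om f\,dx\leq\int_{E^*}G^Bf^*\,dx-c\,A(\Om)^2\,|E|\,\|f\|_{L^1}\,.
$$
In particular, $\sup u_\Om\leq u_B(0)-c\,A(\Om)^2$.
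\item[(iii)] For every $j\geq1$ we have $|\lambda_j(\Om)^{-1}-\lambda_j(B)^{-1}|\leq C_j\sqrt{\lambda_1(\Om)-\lambda_1(B)}$.
\end{itemize}
\end{corollary}

For $\phi(\xi)=\xi^s$ statement (i) is the fractional Faber--Krahn inequality with exponent $2$, in the whole range of $q$ considered in \cite{BCV}. For $\phi(\xi)=\xi$ it gives a new proof of the theorem of \cite{BDV}, and in that case (iii) is known from \cite{BLNP}. On the other hand, our constant degenerates as $t\to0$, so that Theorem~\ref{main} does not imply \eqref{iso}.

The exponent $2$ is optimal for every $\phi$. Indeed, let $N={\rm diag}(1+\eps,(1+\eps)^{-1},1,\dots,1)$ and let $v\in V(B)$ be radial. Since $\phi$ is concave and $\phi(0)=0$, Jensen's inequality on spheres gives
$$
\En(v\circ N)=\int\phi(|N\xi|^2)|\hat v|^2\,d\xi\leq\int\phi\Bigl(\frac{\Tr N^2}{n}|\xi|^2\Bigr)|\hat v|^2\,d\xi\leq(1+C\eps^2)\,\En(v)\,.
$$
Hence the ellipsoid $\Om=N^{-1}B$ satisfies $\Sob_q(\Om)-\Sob_q(B)\leq C\eps^2$, whereas $\alpha(\Om)\geq c\eps$. So the exponent cannot be lowered in (i), nor in \eqref{main1}, from which (i) is deduced.

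The proof of Theorem~\ref{main} uses no penalized problem, no boundary regularity and no second variation. It rests on a single reflection. Given an open half-space $H$, let $\sigma$ be the reflection in $\partial H$, let $d(x):=\dist(x,\partial H)$ and set
\begin{equation}\label{pm}
\Om_+:=(\Om\setminus\sigma\Om)\cap H,\qquad \Om_-:=(\sigma\Om\setminus\Om)\cap H\,.
\end{equation}
For a ball, one of these two sets is always empty. The next result is a quantitative converse. We write $\chi(x):=x/\sqrt{1+|x|^2}$.

\begin{proposition}\label{refl}
There exist $a_0,r,c,K>0$, depending only on $n$, with the following property. Let $|\Om|=|B|$ and $a:=|\Om\Delta B|\in(0,a_0]$, and assume that $\int_\Om\chi\,dx=0$ and $|B_{1/2}\setminus\Om|\leq a/8$. Then there is a half-space $H$ such that $\dist(0,\partial H)\leq Ka$ and
$$
|\Om_+\cap\{d>r\}|\geq ca,\qquad |\Om_-\cap\{d>r\}|\geq ca\,.
$$
\end{proposition}

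We shall see that polarizing $\Om$ with respect to $H$ increases the left hand sides of \eqref{main1} and \eqref{main2} at least by the measure of the trajectories which visit both $\Om_+$ and $\Om_-$ without crossing $\partial H$. By the Markov property this measure is bounded from below by the product of two capacities, one for each set, and this is where the exponent $2$ comes from. For a rough set, no bound of these capacities by volumes can be expected in general. The main observation is that for an almost optimal set such a bound follows from the {\it non quantitative} inequality, applied to $\Om$ with a piece removed. This takes the place of Hopf's lemma. Through a De Giorgi iteration it also takes the place of the boundary Harnack principle.

Some of the ingredients have a history. Polarization of subharmonic functions goes back to Baernstein and Taylor \cite{BT}, and Burchard and Schmuckenschl\"ager \cite{BS} used it, together with Brownian paths, to characterize the equality cases. Reflections yield stability estimates for nonlocal geometric problems in \cite{BC,CFMN}. The lower bound of capacity by volume is an approximate version of Bucur's notion of shape subsolution \cite{Bu}, and our use of it is inspired by the theory of intrinsic ultracontractivity \cite{DS}. The application of Dynkin's formula in Lemma~\ref{extend} is modeled on \cite{BKK}. Finally, the idea of reaching the perturbative regime by a continuous deformation appears in \cite{Ch}.

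\section{Preliminaries}

We write $B_\rho$ for $B_\rho(0)$. The letters $c,C$ denote positive constants depending only on $n,s,M,t$ and on the parameters appearing as subscripts. All of them are locally uniform in $t$.

Let $W$ be the Brownian motion with generator $\Delta$ and let $\eta$ be an independent subordinator with $\Ex\, e^{-\xi\eta_t}=e^{-t\phi(\xi)}$. The process $X_t:=W_{\eta_t}$ has generator $L=-\phi(-\Delta)$. We denote by $\tau_\Om$ its exit time from the open set $\Om$ and by $h_S$ its entrance time in $S$. Then
$$
P_t^\Om f(x)=\Ex_x[f(X_t);\,t<\tau_\Om],\qquad u_\Om(x)=\Ex_x\tau_\Om\,.
$$
The kernel $p_t^\Om$ is symmetric and continuous in $\Om\times\Om$, and $G^\Om f$ is continuous in $\Om$ when $f$ is bounded and $|\Om|<\infty$. The form $\En$ is a Dirichlet form, so that $\En(v,w)\leq0$ for nonnegative $v,w$ with $vw=0$. For these standard facts see \cite{SSV,FOT,CZ}. Given a half-space $H$, we define the {\it crossing time}
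$$
\zeta:=\inf\{\theta\geq0:\,W([0,\eta_\theta])\not\subset H\}\,.
$$
It is convenient to allow $H=\R^n$, in which case $\zeta=\infty$ and $d\equiv\infty$.

By concavity and \eqref{phi} we have $\phi(\xi)\geq\min\{\xi,\xi^s\}/M$. Hence $p_t^\Om\leq(2\pi)^{-n}\int e^{-t\phi(|\xi|^2)}d\xi$, which is finite and tends to zero as $t\to\infty$. Together with the Markov property and the Sobolev embedding this gives, whenever $|\Om|\leq|B_5|$,
\begin{equation}\label{upper}
p_t^\Om\leq C,\qquad u_\Om\leq C,\qquad \|v\|_{L^q}^2\leq C_q\,\En(v)\quad\text{for }v\in V(\Om),\ 1\leq q<\frac{2n}{n-2s}\,.
\end{equation}
In particular $A(\Om)\leq C$ when $|\Om|=|B|$. In the proof of Theorem~\ref{main}, $q$ is a fixed exponent in this range with $q>2$.

For a convex open set $D\subset B$, let $\tilde p_t^D\leq p_t^D$ be the density of the trajectories such that $W([0,\eta_t])\subset D$. This is the expected value of the Brownian Dirichlet kernel of $D$ at time $\eta_t$. Evaluating the Laplace transform of $\eta_t$ at $\xi=1$ and $\xi=N\geq1$, we get
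$$
\Pb(1/N<\eta_t\leq N)\geq e^{-tM}-e^{-N}-e^{1-tN^s/M},
$$
which is positive for large $N$. Therefore
\begin{equation}\label{lower}
\tilde p_t^D(x,y)\geq c_\rho\qquad\text{if $x,y\in D$ have distance at least $\rho$ from $\partial D$}\,.
\end{equation}
It follows that $u_B\geq c_\rho$ in $B_{1-\rho}$.

If $S$ is relatively closed in $\Om$, we define its {\it capacity} by $\capa_\Om(S):=T(\Om)-T(\Om\setminus S)$. The strong Markov property and the variational characterization of the torsion give
\begin{equation}\label{cap}
\capa_\Om(S)=\int\Ex_x\bigl[u_\Om(X_{h_S});\,h_S<\tau_\Om\bigr]\,dx=\min_{v\in V(\Om\setminus S)}\En(u_\Om-v)\,,
\end{equation}
the minimum being attained at $v=u_{\Om\setminus S}$.

The following theorem is obtained from the rearrangement inequality of \cite{BLL} by discretizing time, because the transition densities of $X$ are symmetric decreasing; see \cite{L,BM}.

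\begin{theorem}[Brascamp, Lieb \& Luttinger]\label{bll}
Let $D_1,D_2,D_3$ be open sets of finite measure, let $D_i^*$ be the centered balls with the same volumes and let $f,g\geq0$. Then
$$
\langle f,P_t^{D_1}P_t^{D_2}P_t^{D_3}g\rangle\leq\langle f^*,P_t^{D_1^*}P_t^{D_2^*}P_t^{D_3^*}g^*\rangle,\qquad
\Tr\bigl(P_t^{D_1}P_t^{D_2}P_t^{D_3}\bigr)\leq\Tr\bigl(P_t^{D_1^*}P_t^{D_2^*}P_t^{D_3^*}\bigr)\,.
$$
\end{theorem}

The {\it polarization} $f^H$ of a function $f$ equals $\max\{f,f\circ\sigma\}$ in $H$ and $\min\{f,f\circ\sigma\}$ elsewhere. It is equimeasurable with $f$. The polarization of an open set $\Om$ is the open set
$$
\Om^H:=(\Om\cap\sigma\Om)\cup\bigl((\Om\cup\sigma\Om)\cap H\bigr)\,.
$$
We shall need the following result from \cite{VS}.

\begin{theorem}[Van Schaftingen]\label{vs}
If $|\Om|=|B|$, there is a sequence of half-spaces $H_j$ such that the iterated polarizations $\Om^{H_1\cdots H_j}$ converge to $B$ in $L^1$.
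\end{theorem}

\section{Proof of the theorem}

We prove \eqref{main1} and \eqref{main2} together, with $3t$ in place of $t$. For \eqref{main1} we normalize $\|f\|_{L^1}=\|g\|_{L^1}=1$ and set
$$
k(x,y):=P_t^\Om f(x)\,P_t^\Om g(y),\qquad k^*(x,y):=P_t^Bf^*(x)\,P_t^Bg^*(y)\,.
$$
For \eqref{main2} we set instead $k:=p_{2t}^\Om$ and $k^*:=p_{2t}^B$. In both cases we define, for an open set $D$,
$$
\Phi(D):=\iint k\,p_t^D\,dx\,dy,\qquad\Phi^*(D):=\iint k^*p_t^D\,dx\,dy,\qquad \delta:=\Phi^*(B)-\Phi(\Om)\,.
$$
By Theorem~\ref{bll},
\begin{equation}\label{rearr}
\Phi(D)\leq\Phi^*(D^*)\,.
\end{equation}
In particular $\delta\geq0$, and we have to show that $A(\Om)^2\leq C\delta$. The kernel $k$ vanishes outside $\Om\times\Om$, and
\begin{equation}\label{kbounds}
k(x,y)\leq C\,P_\theta^\Om1(x)\leq C\quad\text{for }0<\theta\leq t/2,\qquad k^*\leq C,\qquad k^*\geq c\quad\text{in }B_{1/2}\times B_{1/2}\,.
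\end{equation}
The upper bounds follow from \eqref{upper} and the semigroup property. The lower bound follows from \eqref{lower}, since $f^*$ and $g^*$ have mass at least $2^{-n}$ in $B_{1/2}$.

Our first lemma says that the kernel of a ball depends on the radius at a linear rate.

\begin{lemma}\label{balls}
For $0<\rho\leq1\leq R\leq2$ we have
$$
\Phi^*(B)-\Phi^*(B_\rho)\geq c\,(1-\rho),\qquad \Phi^*(B_R)-\Phi^*(B)+T(B_R)-T(B)\leq C(R-1)\,.
$$
\end{lemma}

\begin{proof}
Fix a trajectory starting at the origin and set $\Psi(x):=\sup_{\theta\leq t}|x+X_\theta|$. This function is convex and $1$-Lipschitz, and $|\nabla\Psi|=1$ almost everywhere. The set $\{\Psi\leq\varrho\}$ is a convex subset of $\overline B_\varrho$, and for $\varrho\leq2$ it is empty unless $\tau_{B_5}>t$. The coarea formula thus gives
$$
\iint\bigl(p_t^{B_R}-p_t^B\bigr)\,dx\,dy\leq\Ex_0\bigl|\{1\leq\Psi\leq R\}\bigr|\leq C(n)(R-1)\,\Pb_0(\tau_{B_5}>t)\,.
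$$
This proves the upper bound for $\Phi^*$ and, after integration in $t$, the one for $T$.

By \eqref{lower}, with probability at least $c$ the trajectory stays in $B_{15/16}$ up to time $t$ and satisfies $|X_{t/2}|>7/8$ and $|X_t|<1/8$. In this case let $e:=X_{t/2}/|X_{t/2}|$ and take $x\perp e$ with $|x|<1/32$. Then $\Psi(x)\leq31/32$ and $\Psi(x+e/4)>1$. All the points $x'$ of the segment $[x,x+e/4]$ satisfy $x'\in B_{1/2}$ and $x'+X_t\in B_{1/2}$. Since $\Psi$ is $1$-Lipschitz, those with $\rho<\Psi(x')<1$ fill a length of at least $(1-\rho)/32$. Integrating in $x$ and taking the expectation, we obtain
$$
\iint_{B_{1/2}\times B_{1/2}}\bigl(p_t^B-p_t^{B_\rho}\bigr)\,dx\,dy\geq c\,(1-\rho)\,,
$$
and we conclude by \eqref{kbounds}.
\end{proof}

Next we show that in an almost optimal set capacity controls volume.

\begin{lemma}\label{thick}
There is a constant $C_0$ such that, for $D=\Om$,
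\begin{equation}\label{thickeq}
|S|\leq C_0\bigl(\capa_D(S)+\delta\bigr)\qquad\text{for every compact }S\subset D\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $|B_\rho|=|B|-|S|$. By \eqref{rearr} and Lemma~\ref{balls},
$$
\Phi(\Om)-\Phi(\Om\setminus S)\geq\Phi^*(B)-\delta-\Phi^*(B_\rho)\geq c|S|-\delta\,.
$$
On the other hand, by \eqref{kbounds}, for every $\theta\in(0,t/2)$ the left hand side is at most
$$
C\bigl\langle P_\theta^\Om1,(P_t^\Om-P_t^{\Om\setminus S})1\bigr\rangle\leq C\bigl\langle1,(P_{t+\theta}^\Om-P_{t+\theta}^{\Om\setminus S})1\bigr\rangle\,.
$$
The integral of the last expression in $\theta$ does not exceed $C\capa_\Om(S)$.
\end{proof}

We call an open set $D$ with $|D|=|B|$ {\it $\delta$-thick} if it satisfies \eqref{thickeq}. Thus $\Om$ and its reflections are $\delta$-thick. Applying the lemma to the ball, in the case of the trace, we see that $B$ is $0$-thick.

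In a thick set the process spends only a small fraction of its expected life in a given set of small measure, unless it starts from an exceptional set of measure $O(\delta)$.

\begin{lemma}\label{degiorgi}
For every $\eps>0$ there exists $\mu>0$ such that, if $D$ is $\delta$-thick, $Y\subset D$ and $|Y|\leq\mu$, then
$$
\bigl|\{G^D1_Y>\eps\,u_D\}\bigr|\leq2C_0\delta\,.
$$
\end{lemma}

\begin{proof}
Write $u=u_D$. For $\ell\geq0$ set $w:=(G^D1_Y-\ell u)_+\in V(D)$ and let $Z_\ell$ be the open set $\{w>0\}$. We have
$$
\En(w)\leq\En(G^D1_Y-\ell u,w)\leq\int_Yw\,dx\leq|Y\cap Z_\ell|^{1-1/q}\|w\|_{L^q}\,.
$$
By \eqref{upper} it follows that $\En(w)\leq C|Y\cap Z_\ell|^{1+\gamma}$, where $\gamma:=1-2/q>0$.

Let $\ell'>\ell$, let $S\subset Z_{\ell'}$ be compact and put $z:=w/(\ell'-\ell)$. Since $z>u$ in a neighborhood of $S$, the function $(u-z)_+$ belongs to $V(D\setminus S)$. Hence $\capa_D(S)\leq\En(u\wedge z)$ by \eqref{cap}. Moreover $\En(u\wedge z)\leq\En(z)$, because $z=u\wedge z+(z-u)_+$ and
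$$
\En\bigl(u\wedge z,(z-u)_+\bigr)=\int_D(z-u)_+\,dx-\En\bigl((u-z)_+,(z-u)_+\bigr)\geq0\,.
$$
Using \eqref{thickeq} and taking the supremum over $S$, we find
$$
|Z_{\ell'}|\leq C_0\delta+C(\ell'-\ell)^{-2}|Y\cap Z_\ell|^{1+\gamma}\,.
$$
Now let $\ell_j:=\eps(1-2^{-j})$, $m_0:=|Y|$ and $m_j:=|Z_{\ell_j}|$ for $j\geq1$. Suppose that $|Z_\eps|>2C_0\delta$. As $m_{j+1}\geq|Z_\eps|$, the term $C_0\delta$ can be absorbed, and
$$
m_{j+1}\leq C\eps^{-2}4^jm_j^{1+\gamma}\qquad\text{for all }j\geq0\,.
$$
If $m_0\leq\mu$ and $\mu$ is small enough, this forces $m_j\to0$, which contradicts $|Z_\eps|>0$.
\end{proof}

The capacity of $S$ counts all the trajectories which visit $S$. The next lemma shows that a definite fraction of this count is realized by short trajectories which never cross $\partial H$ and have both endpoints in a prescribed set of almost full measure.

\begin{lemma}\label{extend}
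For every $r>0$ there exist $\mu_r,c_r>0$ with the following property. Let $D$ be $\delta$-thick, let $H$ be a half-space or $\R^n$, and let $U\subset H$ be a Borel set with $|(D\cap H)\setminus U|\leq\mu_r$. Then there is an open set $Z$, with $|Z|\leq2C_0\delta$, such that for every relatively closed $S\subset D$ contained in $(H\cap\{d\geq r\})\setminus Z$ one can find $\theta\in(0,t/5]$ for which
\begin{equation}\label{ext}
m(\theta):=\int_U\Pb_y\bigl(h_S\leq\theta<\tau_D\wedge\zeta,\ X_\theta\in U\bigr)\,dy\geq c_r\capa_D(S)\,.
\end{equation}
\end{lemma}

\begin{proof}
Set $u:=u_D$, $t_0:=t/10$, $\vartheta:=t_0\wedge\tau_D$ and
$$
v_0(x):=\Ex_x[\vartheta\wedge\zeta],\qquad v(x):=\Ex_x\int_0^{\vartheta\wedge\zeta}1_U(X_\theta)\,d\theta\,.
$$
We claim that
\begin{equation}\label{dynkin}
u\leq C_rv_0\qquad\text{in }H\cap\{d\geq r\}\,.
\end{equation}
If $H$ is a half-space, take a smooth function $\psi$ of the signed distance from $\partial H$ which is odd, takes values in $[0,1]$ in $H$, and equals $1$ in $H\cap\{d\geq r\}$. Then $L\psi$ is odd and $|L\psi|\leq C_r$. By the reflection principle,
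$$
\psi(X_\theta)1_{\{\theta<\zeta\}}-\int_0^{\theta\wedge\zeta}L\psi(X_{\theta'})\,d\theta'
$$
is a martingale. Stopping it at $\vartheta$, we get for $x\in H\cap\{d\geq r\}$
$$
1=\psi(x)\leq\Pb_x(\vartheta<\zeta)+C_rv_0(x),\qquad\text{that is,}\qquad\Pb_x(\zeta\leq\vartheta)\leq C_rv_0(x)\,.
$$
The last inequality is trivial if $H=\R^n$. Since $u$ is bounded, the strong Markov property gives
$$
u(x)\leq v_0(x)+C\,\Pb_x(\zeta\leq\vartheta)+C\,\Pb_x(\vartheta\wedge\zeta=t_0)\,.
$$
The last probability is at most $v_0(x)/t_0$, and \eqref{dynkin} follows.

Let $\eps:=1/(2C_r)$, with $C_r$ as in \eqref{dynkin}, and let $\mu_r$ be given by Lemma~\ref{degiorgi}. Set $Y:=(D\cap H)\setminus U$ and $Z:=\{G^D1_Y>\eps u\}$. Then $Z$ is open, $|Z|\leq2C_0\delta$, and
\begin{equation}\label{vu}
v\geq v_0-G^D1_Y\geq\eps u\qquad\text{on }S\,.
\end{equation}
We use this inequality once at each end of the trajectory. By the strong Markov property at $h_S$,
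$$
\int_0^{2t_0}m(\theta)\,d\theta\geq\eps I,\qquad\text{where}\quad I:=\int_U\Ex_y\bigl[u(X_{h_S});\,h_S\leq t_0,\ h_S<\tau_D\wedge\zeta\bigr]\,dy\,.
$$
Consider the measure on trajectories of finite duration under which the starting point and the duration have Lebesgue distribution. Then $I$ is the measure of the trajectories which stay in $D$, start in $U$, and visit $S$ within time $t_0$ and before crossing $\partial H$. The measure is invariant under time reversal of the pair $(W,\eta)$. (Reversal exchanges values with left limits, which by quasi-left continuity does not affect these events.) Therefore $I$ is also the measure of the trajectories which stay in $D$, end in $U$, and visit $S$ at most $t_0$ before the end, with no crossing after this visit. Keeping only those for which the first visit to $S$ has this property, and using \eqref{vu} and \eqref{cap}, we obtain
$$
I\geq\int\Ex_x\bigl[v(X_{h_S});\,h_S<\tau_D\bigr]\,dx\geq\eps\capa_D(S)\,.
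$$
This proves \eqref{ext} for some $\theta\in(0,2t_0]$.
\end{proof}

The last lemma is the polarization inequality with a remainder. For a kernel $\kappa$, points $x,y\in H$ and $i,j\in\{0,1\}$ we write
$$
\kappa_{ij}(x,y):=\kappa(x,y)+(-1)^i\kappa(\sigma x,y)+(-1)^j\kappa(x,\sigma y)+(-1)^{i+j}\kappa(\sigma x,\sigma y)\,.
$$
We denote by $\Gamma(x,y)$ the density at time $t$ of the trajectories from $x$ to $y$ which satisfy $\zeta>t$, stay in $\Om\cup\sigma\Om$, and visit both sets $\Om_+$ and $\Om_-$ defined in \eqref{pm}.

\begin{lemma}\label{polar}
Let $H$ be a half-space and let $\delta^H$ be the deficit obtained by replacing $\Om,f,g$ with $\Om^H,f^H,g^H$. Then
$$
\delta\geq\delta^H+\frac14\iint_{H\times H}k_{00}\,\Gamma\,dx\,dy\,.
$$
\end{lemma}

\begin{proof}
Start $W$ at $x\in H$ or at $\sigma x$ with equal probabilities, and let $W'$ be the path folded into $\overline H$. Call {\it excursions} the connected components $J$ of $\{\theta\in[0,\eta_t]:\,W'_\theta\notin\partial H\}$. Conditionally on $W'$ and $\eta$, the path $W$ is obtained from $W'$ by reflecting each excursion with probability $1/2$, independently of the others; see \cite[Chapter~XII]{RY}.

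Let $\mathcal R:=\eta([0,t])$. Denote by $e_J^+$, $e_J^-$ and $e_0$ the indicators of the events
$$
W'(J\cap\mathcal R)\subset\Om,\qquad W'(J\cap\mathcal R)\subset\sigma\Om,\qquad W'(\mathcal R)\cap\partial H\subset\Om\,,
$$
respectively. For every bounded Borel function $\varphi$ on $H$ we then have
\begin{equation}\label{exc}
\frac12\int_H(p_t^\Om)_{ij}(x,y)\varphi(y)\,dy=\Ex\Bigl[\varphi(W'_{\eta_t})\,e_0\prod_J\frac{e_J^++(-1)^{\nu(J)}e_J^-}{2}\Bigr]\,,
\end{equation}
where $\nu(J):=i\,1_J(0)+j\,1_J(\eta_t)$. When $\Om$ is replaced by $\Om^H$, the indicator $e_0$ is unchanged, $e_J^-$ becomes $\min\{e_J^+,e_J^-\}$, and $e_J^+$ becomes at least $\max\{e_J^+,e_J^-\}$. Hence each new factor in \eqref{exc} dominates the absolute value of the old one. For the trajectories counted by $\Gamma$ there is only one excursion, and its factor passes from $0$ to $1/2$. Therefore, almost everywhere in $H\times H$,
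\begin{equation}\label{blocks}
|(p_t^\Om)_{ij}|\leq(p_t^{\Om^H})_{ij},\qquad(p_t^\Om)_{00}+\Gamma\leq(p_t^{\Om^H})_{00}\,.
\end{equation}
Let $k'$ be the kernel built from $\Om^H,f^H,g^H$ as $k$ is built from $\Om,f,g$. Polarization preserves the even part of a function and, in $H$, replaces the odd part by its absolute value. So the first inequality in \eqref{blocks}, which holds at all times, implies $|k_{ij}|\leq k'_{ij}$. It follows that
$$
\delta-\delta^H=\frac14\sum_{i,j}\iint_{H\times H}\Bigl(k'_{ij}(p_t^{\Om^H})_{ij}-k_{ij}(p_t^\Om)_{ij}\Bigr)\,dx\,dy\geq\frac14\iint_{H\times H}k_{00}\,\Gamma\,dx\,dy\,.\qedhere
$$
\end{proof}

We can now put the pieces together.

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Let $\eps>0$ be a small constant, to be fixed in the course of the proof. Since $A(\Om)\leq C$, we may assume that $\delta\leq\eps$. In the first three steps we also assume that $\alpha(\Om)\leq\eps$.

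By \eqref{kbounds} and \eqref{lower} we have $\Phi(\Om)=\Phi^*(B)-\delta\geq c$, and so $\iint k\geq c$ by \eqref{upper}. As $k$ is bounded and vanishes outside $\Om\times\Om$, there are $\mu_0,c_0>0$ such that
\begin{equation}\label{mass}
\iint_{U\times U}k\,dx\,dy\geq c_0\qquad\text{whenever }|\Om\setminus U|\leq\mu_0\,.
\end{equation}

\noindent\textbf{Step 1:} We choose the center and reduce the problem to an estimate of the symmetric difference.

The convex function $z\mapsto\int_\Om(\sqrt{1+|x-z|^2}-\sqrt{1+|x|^2})\,dx$ is coercive, and so it has a minimum point. After a translation we may therefore assume that $\int_\Om\chi\,dx=0$. If $B_1(z)$ realizes $\alpha(\Om)$, then
$$
c\min\{|z|,1\}\leq\Bigl|\int_{B_1(z)}\chi\,dx\Bigr|\leq\alpha(\Om)\,,
$$
the first inequality being due to the fact that $\chi$ is odd and $D\chi$ is positive definite. Hence $a:=|\Om\Delta B|\leq C\eps$. We claim that
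\begin{equation}\label{close}
\capa_B(B\setminus\Om)=T(B)-T(B\cap\Om)\leq C(a+\delta)\,.
\end{equation}
A trajectory which stays in $B$ but not in $\Om$ stays in $B\cup\Om$ but not in $\Om$. Thus, by \eqref{rearr} and Lemma~\ref{balls},
\begin{equation}\label{super}
\Phi(B)-\Phi(B\cap\Om)\leq\Phi(B\cup\Om)-\Phi(\Om)\leq Ca+\delta\,.
\end{equation}
Apply Lemma~\ref{extend} with $r=1$ to the $0$-thick set $B$, taking $H=\R^n$, $S=B\setminus\Om$ and $U=B_\varrho$. Here the constant $\varrho<1$ is so close to $1$ that $|B\setminus B_\varrho|\leq\min\{\mu_1,\mu_0/2\}$. Note that $Z$ is empty, being an open null set. To each trajectory counted in \eqref{ext} attach, before and after, a trajectory in $B$ of duration $(t-\theta)/2$. By \eqref{lower} we obtain
$$
p_t^B-p_t^{B\cap\Om}\geq c\,m(\theta)\geq c\capa_B(B\setminus\Om)\qquad\text{in }U\times U\,.
$$
For small $\eps$ we may use \eqref{mass}, and \eqref{close} follows from \eqref{super}.

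Exactly as in \eqref{super}, we have $T(B)-T(B\cap\Om)\leq T(B\cup\Om)-T(\Om)$. To bound the latter difference we write
$$
T(B\cup\Om)-T(\Om)\leq\bigl[T(B\cup\Om)-T(B)\bigr]+\bigl[T(B)-T(B\cap\Om)\bigr]\,.
$$
The first bracket is at most $Ca$, by Theorem~\ref{bll} and Lemma~\ref{balls}, and the second is estimated in \eqref{close}. Comparing $u_\Om$ and $u_B$ with $u_{B\cup\Om}$, we conclude that
\begin{equation}\label{Aa}
A(\Om)\leq a+\|u_\Om-u_B\|_{L^1}\leq C(a+\delta)\,.
\end{equation}
It is thus enough to prove that $a^2\leq C\delta$, and we may assume that $\delta<a$.

Finally, the function $u_B-u_{B\cap\Om}$ is at least $c$ in $B_{1/2}\setminus\Om$, and its energy equals $\capa_B(B\setminus\Om)$. By \eqref{upper} and \eqref{close}, for small $\eps$,
$$
|B_{1/2}\setminus\Om|\leq Ca^{q/2}\leq a/8\,.
$$
So Proposition~\ref{refl}, whose proof is postponed to the end of the section, applies. Let $H$ and $r=r(n)$ be the half-space and the constant that it provides.

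\noindent\textbf{Step 2:} We construct a large set $U\subset H$ in which any two points are well connected. Precisely, let $\kappa_\theta$ be the density of the trajectories with $\theta<\tau_\Om\wedge\zeta$. We claim that for small $\eps$ there is a Borel set $U\subset H$ such that
\begin{equation}\label{core}
\bigl|((\Om\cup\sigma\Om)\cap H)\setminus U\bigr|\leq\mu:=\min\{\mu_r,\mu_0/2\},\qquad
\kappa_\theta\geq c\quad\text{a.e.\ in }U\times U\text{ for }\theta\in[t/5,t/3]\,.
\end{equation}
Let $D_\rho$ be the convex set of the points of $B\cap H$ at distance greater than $\rho$ from $\partial(B\cap H)$. Fix a constant $\rho$ so small that $|(B\cap H)\setminus D_\rho|\leq\mu/2$, and set
$$
\pi(x):=\Pb_x\bigl(\tau_\Om<\tau_{B_{1-\rho/2}}\bigr)\,.
$$
Since $u_B\geq c$ in $B_{1-\rho/2}$, formulas \eqref{cap} and \eqref{close} give $\int\pi\,dx\leq Ca$.

Let $\tilde p_\theta:=\tilde p_\theta^{D_{\rho/2}}$, and let $\hat p_\theta\leq\kappa_\theta$ be the density of those trajectories counted by $\tilde p_\theta$ which stay in $\Om$. Both kernels are symmetric, satisfy the semigroup property and are bounded by the free kernel. Moreover $\int(\tilde p_\theta-\hat p_\theta)(x,y)\,dy\leq\pi(x)$. Denoting the composition of kernels by $\circ$, we get
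$$
\tilde p_\theta-\hat p_\theta=(\tilde p_{\theta/2}-\hat p_{\theta/2})\circ\tilde p_{\theta/2}+\hat p_{\theta/2}\circ(\tilde p_{\theta/2}-\hat p_{\theta/2})\leq C_1\bigl(\pi(x)+\pi(y)\bigr)\,.
$$
By \eqref{lower}, $\tilde p_\theta\geq c_1$ in $D_\rho\times D_\rho$. Hence $\kappa_\theta\geq c_1/2$ in $U\times U$, where
$$
U:=\{x\in D_\rho:\,\pi(x)\leq c_1/(4C_1)\}\,.
$$
Now $|D_\rho\setminus U|\leq Ca$, and $|(\Om\cup\sigma\Om)\setminus B|\leq Ca$ because $\dist(0,\partial H)\leq Ka$. This proves \eqref{core} for small $\eps$, and we fix $\eps$ accordingly. Applying \eqref{mass} to $U\cup\sigma U$ we also have
\begin{equation}\label{mass2}
\iint_{U\times U}k_{00}\,dx\,dy\geq c_0\,.
\end{equation}

\noindent\textbf{Step 3:} We show that $a^2\leq C\delta$.

By \eqref{core} we can apply Lemma~\ref{extend} to the $\delta$-thick sets $\Om$ and $\sigma\Om$, with the same $H$ and $U$. Let $Z_+$ and $Z_-$ be the two exceptional sets. By Proposition~\ref{refl} and inner regularity there are compact sets
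$$
S_\pm\subset(\Om_\pm\cap\{d>r\})\setminus Z_\pm\qquad\text{with}\qquad|S_\pm|\geq ca-2C_0\delta\,.
$$
By \eqref{thickeq}, both $\capa_\Om(S_+)$ and $\capa_{\sigma\Om}(S_-)$ are at least $ca-3\delta$. Thus either $a\leq C\delta$, and we are done, or both capacities are at least $ca$. In the second case, let $\theta_\pm\leq t/5$ be the times given by Lemma~\ref{extend} and let $m_\pm\geq ca$ be the corresponding values of the integral in \eqref{ext}.

Put $\theta:=(t-\theta_+-\theta_-)/3\in[t/5,t/3]$ and consider the trajectories made of five consecutive pieces, all with endpoints in $U$. The first, third and fifth are counted by $\kappa_\theta$, the second by $m_+$ and the fourth by $m_-$. Such a trajectory has duration $t$, does not cross $\partial H$, stays in $\Om\cup\sigma\Om$, and visits both $\Om_+$ and $\Om_-$. By the Markov property and \eqref{core},
$$
\Gamma\geq c\,m_+m_-\geq ca^2\qquad\text{a.e.\ in }U\times U\,.
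$$
Lemma~\ref{polar} and \eqref{mass2} now give $\delta\geq ca^2$. In view of \eqref{Aa}, the theorem is proved whenever $\alpha(\Om)\leq\eps$.

\noindent\textbf{Step 4:} It remains to treat the case $\alpha(\Om)>\eps$.

By Theorem~\ref{vs}, finitely many polarizations of $\Om$ lead to a set $\Om'$ with $\alpha(\Om')>\eps$ and $\alpha((\Om')^H)\leq\eps$ for some half-space $H$. Let us translate $H$ so that it invades $\R^n$. The set $(\Om')^H$ varies continuously in $L^1$ and converges to $\Om'$. Hence for some position of $H$ the set $\Om'':=(\Om')^H$ satisfies $\alpha(\Om'')=\eps$.

Apply the same polarizations to $f$ and $g$, and let $\delta''$ be the resulting deficit. By Lemma~\ref{polar} and the case already proved,
$$
\delta\geq\delta''\geq c\,A(\Om'')^2\geq c\,\eps^2\,.
$$
Since $A(\Om)\leq C$, the proof is complete.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor}}]
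Integrate \eqref{main1} over $t\in[1,2]$, and use Theorem~\ref{bll} for the remaining times. We obtain
\begin{equation}\label{green}
\langle f,G^\Om g\rangle\leq\langle f^*,G^Bg^*\rangle-c\,A(\Om)^2\|f\|_{L^1}\|g\|_{L^1}\,.
\end{equation}
The choice $g=1_E$ gives (ii), and the estimate of $\sup u_\Om$ follows by taking $f=1$ and shrinking $E$ to a point.

To prove (i), recall that by duality
$$
\Sob_q(\Om)^{-1}=\sup\{\langle f,G^\Om f\rangle:\,f\geq0,\ \|f\|_{L^{q'}}=1\}\,,
$$
and that $c_q\leq\Sob_q(B)\leq C_q$. Fix $\bar q\in(q,2n/(n-2s))$. For $f$ as above, \eqref{upper} and interpolation give
$$
\langle f,G^\Om f\rangle\leq C_q\|f\|_{L^{\bar q'}}^2\leq C_q\|f\|_{L^1}^\beta
$$
for some $\beta=\beta(q,\bar q)>0$. So either $\langle f,G^\Om f\rangle\leq\frac12\Sob_q(B)^{-1}$ or $\|f\|_{L^1}\geq c_q$. Using $A(\Om)\leq C$ in the first case and \eqref{green} in the second, we get $\Sob_q(\Om)^{-1}\leq\Sob_q(B)^{-1}-c_qA(\Om)^2$. This implies (i).

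For (iii) we argue as in \cite{Bu}. Let $D:=\Om\cup B_1(z)$ and let $D'$ be either $\Om$ or $B_1(z)$. Since $\lambda_j(D)\leq\lambda_j(B)\leq C_j$, by \eqref{upper} every $v$ in the span of the first $j$ eigenfunctions of $D$ satisfies $\|v\|_{L^\infty}\leq C_j\|v\|_{L^2}$. The operator $G^D-G^{D'}$ preserves positivity, and so
$$
\langle v,(G^D-G^{D'})v\rangle\leq\|v\|_{L^\infty}^2\,[T(D)-T(D')]\,.
$$
The min-max principle then yields $0\leq\lambda_j(D)^{-1}-\lambda_j(D')^{-1}\leq C_j[T(D)-T(D')]$. Now $T(D)-T(B)\leq C|\Om\Delta B_1(z)|$ by Theorem~\ref{bll} and Lemma~\ref{balls}, and $T(B)-T(\Om)\leq\|u_\Om-u_{B_1(z)}\|_{L^1}$. Optimizing in $z$ we find $|\lambda_j(\Om)^{-1}-\lambda_j(B)^{-1}|\leq C_jA(\Om)$, and we conclude by (i) with $q=2$.
\end{proof}

We are left with the geometric statement used in Step 1.

\begin{proof}[\textbf{Proof of Proposition \ref{refl}}]
In this proof all constants depend only on $n$. For $e\in\partial B$ and $\ell>0$ consider the half-space $H=\{x\cdot e<\ell\}$ and the weight
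$$
\omega(x):=|\chi(x-\ell e)\cdot e|=\frac{d(x)}{\sqrt{1+|x-\ell e|^2}}\leq\min\{1,d(x)\}\,,
$$
which is invariant under $\sigma$. Since $\chi$ is the gradient of a convex function,
\begin{equation}\label{moment}
\int_{\Om_-}\omega\,dx-\int_{\Om_+}\omega\,dx=\int_\Om\chi(x-\ell e)\cdot e\,dx\leq\int_\Om\chi(x)\cdot e\,dx=0\,.
\end{equation}
We claim that for a suitable $K$ there exist $e$ and $\ell\in(0,Ka)$ such that
\begin{equation}\label{claim}
\int_{\Om_-}\omega\,dx\geq ca\,.
\end{equation}
This is enough. Indeed, by \eqref{moment} the same bound holds for $\Om_+$. Moreover $|\Om_\pm|\leq2a+|B\Delta\sigma B|\leq Ca$, and therefore
$$
|\Om_\pm\cap\{d>r\}|\geq\int_{\Om_\pm}\omega\,dx-r|\Om_\pm|\geq ca-Cra\,.
$$
It then suffices to choose $r$ small.

To prove \eqref{claim} we average over $e$ and $\ell$. The set $\sigma\Om_-$ consists of the points $y\in\Om$ such that $y\cdot e>\ell$ and $x:=\sigma y\notin\Om$. For fixed $y$, polar coordinates give
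$$
dx=2|x-y|^{n-1}\,d\ell\,de,\qquad\ell=\frac{|y|^2-|x|^2}{2|x-y|}\,.
$$
Let $N$ be a large constant and $r_0\in(0,1)$ a small one, both to be chosen, and set $K:=2N/r_0$. We take $a_0$ so small that $Ka_0\leq1/4$. Let $\mathcal P$ be the set of the pairs $(x,y)$ such that
$$
x\notin\Om,\qquad y\in\Om,\qquad|y|\geq1/2,\qquad0<|y|-|x|<2Na,\qquad|x-y|\geq r_0|y|\,.
$$
For these pairs $0<\ell<Ka$, $\omega(y)\geq cr_0$ and $|x-y|\leq2|y|$. Hence
$$
\int_{\partial B}\int_0^{Ka}\int_{\Om_-}\omega\,dx\,d\ell\,de\geq cr_0\,\mathcal I,\qquad\text{where}\quad\mathcal I:=\iint_{\mathcal P}|y|^{1-n}\,dx\,dy\,,
$$
and \eqref{claim} will follow once we show that $\mathcal I\geq ca^2$. Recall that $|\Om\setminus B|=|B\setminus\Om|=a/2$. We distinguish three cases.

\textit{Case 1:} $|\Om\setminus B_{1+Na}|\geq a/4$. For $y\in\Om\setminus B_{1+Na}$, the half shell
$$
\{x:\,|y|-Na<|x|<|y|,\ x\cdot y<0\}
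$$
lies outside $B$ and has measure at least $a|y|^{n-1}$, if $N$ is large. It meets $\Om$ in a set of measure at most $a/2$, and all its other points $x$ satisfy $(x,y)\in\mathcal P$. Thus $\mathcal I\geq a^2/8$.

\textit{Case 2:} $|B_{1-Na}\setminus(B_{1/2}\cup\Om)|\geq a/8$. For $x$ in this set, the half shell
$$
\{y:\,|x|<|y|<|x|+Na,\ x\cdot y<0\}
$$
lies in $B$ and has measure at least $a$, if $N$ is large. Up to a set of measure at most $a/2$, its points belong to $\Om$ and satisfy $(x,y)\in\mathcal P$. Thus $\mathcal I\geq a^2/16$. We now fix $N$.

\textit{Case 3:} Neither of the above holds. Since $|B_{1/2}\setminus\Om|\leq a/8$, the two sets
$$
E_{\rm in}:=B\setminus(B_{1-Na}\cup\Om),\qquad E_{\rm out}:=(\Om\cap B_{1+Na})\setminus B
$$
both have measure at least $a/4$. If $y\in E_{\rm out}$, then $|E_{\rm in}\cap B_{2r_0}(y)|\leq CNa\,r_0^{n-1}\leq a/8$ for $r_0$ small, because $n\geq2$. All the remaining points $x\in E_{\rm in}$ satisfy $(x,y)\in\mathcal P$. Thus $\mathcal I\geq2^{1-n}a^2/32$, and the proof is finished.
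\end{proof}

\end{document}
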